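\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\DeclareMathOperator{\MCE}{MCE}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\lsp}{span}
\newcommand{\CC}{\mathbb C}
\newcommand{\NN}{\mathbb N}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Ff}{\mathcal F}
\newcommand{\Gg}{\mathcal G}
\newcommand{\Hh}{\mathcal H}
\newcommand{\Kk}{\mathcal K}
\newcommand{\Oo}{\mathcal O}
\newcommand{\Pp}{\mathcal P}
\newcommand{\Vv}{\mathcal V}
\newcommand{\one}{\mathbf 1}

\begin{document}
\title[The critical regularity of classification]{The critical regularity for classifying\\ the $C^*$-algebras of higher-rank graphs}
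\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The $C^*$-algebra of a finite higher-rank graph is filtered by the lengths of paths, and this gives a notion of H\"older regularity for homomorphisms. We determine how regular the isomorphisms in the Kirchberg--Phillips classification of these algebras can be. In every rank the critical exponent is $1$.

For strongly connected aperiodic graphs of arbitrary ranks, every isomorphism is a limit of isomorphisms which, together with their inverses, are H\"older of every exponent less than $1$. Thus $K$-theory classifies the algebras together with their H\"older subalgebras. In contrast, a unital homomorphism which is H\"older of some exponent greater than $1$ cannot lower the rank, provided its domain satisfies a growth condition on minimal common extensions.
\end{abstract}
\maketitle

\section{Introduction}

Kumjian and Pask introduced higher-rank graphs and their $C^*$-algebras in \cite{KP}. By viewing these graphs as product systems, Raeburn and Sims \cite{RS} identified the relation
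\begin{equation}\label{eq:MCE}
s_\mu^*s_\nu=\sum_{\mu\alpha=\nu\beta\in\MCE(\mu,\nu)}s_\alpha s_\beta^*,
\end{equation}
where the sum is over minimal common extensions, as the one on which a general theory should be built, and that theory was developed in \cite{RSY}. It is natural to ask how much of a graph can be recovered from its algebra. In the basic case of a finite, strongly connected and aperiodic graph, the Kirchberg--Phillips theorem \cite{Ki,Ph} says that only $K$-theory survives. Even the rank is lost: the $k$-fold tensor power of $\Oo_2$ comes from a $k$-graph, and it is isomorphic to $\Oo_2$ by a theorem of Elliott \cite{Ro1}.

The algebraic picture is quite different. Ara and Corti\~nas \cite{AC} distinguished the tensor powers of the Leavitt algebra $L_2$, and Brownlowe and S{\o}rensen \cite{BS} showed that $L_2\otimes L_2$ has no unital $*$-embedding in $L_2$ over $\ZZ$. There are similar results for $L^p$-operator algebras \cite{CGT,GG}. So somewhere between polynomials in the generators and their norm limits, the rank disappears. The proofs of the classification theorem do not say where, since they give no control over the isomorphisms they produce. The object of this paper is to locate the transition.

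Relation \eqref{eq:MCE} implies that the subspaces $A_n$ spanned by the $s_\mu s_\nu^*$ with degrees at most $(n,\dots,n)$ satisfy $A_nA_m\subset A_{n+m}$. Following the theorems of Jackson and Bernstein, we call an element $\alpha$-H\"older if its distance from $A_n$ is $O(n^{-\alpha})$. A homomorphism is $\alpha$-H\"older if the images of the generators are.

Below exponent $1$ we find complete flexibility. Let $\Lambda$ be finite, strongly connected and aperiodic. Every unital homomorphism of $C^*(\Lambda)$ into \emph{any} filtered purely infinite simple $C^*$-algebra is a limit of homomorphisms with approximation rate $O(n^{-1}\log^cn)$ (Theorem~\ref{thm:dense}). Every isomorphism between the algebras of two such graphs, whatever their ranks, is a limit of isomorphisms which are $\alpha$-H\"older in both directions for all $\alpha<1$ (Theorem~\ref{thm:iso}).

Above exponent $1$ the rank reappears. If a unital homomorphism from the algebra of a nondegenerate $k$-graph to that of an $l$-graph has summable approximation errors, then $k\le l$ (Theorem~\ref{thm:rank}). Nondegeneracy is a bound on the size of $\MCE(\mu,\nu)$ which holds, for instance, for the graphs of tensor products of simple Cuntz--Krieger algebras. We do not decide whether the rate $O(1/n)$ itself can always be achieved.

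The flexibility theorems do not use the classification theorem, but they borrow from its proof. Averaging over Rokhlin towers and approximate intertwining are used as in \cite{Ro1,Ro2}, and we cut homotopies into direct summands as in \cite{Ph}. We also use the scaling elements of \cite{BC} and the Bott--Dirac operator \cite{HKT}, and our bookkeeping is in the spirit of quantitative $K$-theory \cite{OY}. The main step is an index construction which converts one approximately invariant projection into a sequence of them with almost optimal estimates. The rigidity theorem is an operator-algebraic relative of Aanderaa's theorem that $k-1$ tapes cannot simulate $k$ in real time \cite{Aa}, and its proof is suggested by directional entropy \cite{Mi}. A threshold at decay $1/n$ also occurs in the index theory of spin chains \cite{RWW}.

After fixing notation, we estimate long products in \S\ref{sec:products} and prove an effective form of aperiodicity in \S\ref{sec:markers}. In \S\ref{sec:F} we build a $C^*$-algebra of controlled sequences, and in \S\ref{sec:index} we attach to each homomorphism a class in its $K$-theory. The flexibility theorems follow in \S\ref{sec:dense} and \S\ref{sec:iso}. Section~\ref{sec:rank} proves the rigidity theorem and depends only on \S\S\ref{sec:prelim}--\ref{sec:products}. The last section gives the consequences for classification.

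\section{Preliminaries}\label{sec:prelim}

\subsection{Higher-rank graphs}
We use the conventions of \cite{KP}, in which $r$ and $s$ are the reverse of those in \cite{RS}. Every $k$-graph $\Lambda$ in this paper has $k\geq1$, has no sources, and is \emph{finite}: each $\Lambda^p=d^{-1}(p)$ is finite and nonempty. The algebra $C^*(\Lambda)$ is universal for partial isometries $s_\lambda$ such that the $s_v$ for $v\in\Lambda^0$ are orthogonal projections, $s_\lambda s_\mu=s_{\lambda\mu}$ when $s(\lambda)=r(\mu)$, $s_\lambda^*s_\lambda=s_{s(\lambda)}$, and $s_v=\sum_{\lambda\in v\Lambda^p}s_\lambda s_\lambda^*$. These relations imply \eqref{eq:MCE}.

We write $S_p$ for the row $(s_\lambda)_{\lambda\in\Lambda^p}$, so that $S_pS_p^*=1$, and $\Gg$ for the set of \emph{generators} $s_\lambda$ with $d(\lambda)\in\{0,e_1,\dots,e_k\}$. For homomorphisms we put $\|\varphi-\psi\|_\Gg=\max_{g\in\Gg}\|\varphi(g)-\psi(g)\|$; this metric gives the point-norm topology. We write $|p|=\max_i|p_i|$, $\one=(1,\dots,1)$ and $I_L=\{0,\dots,L-1\}^k$. The letter $C$ denotes constants which may change from line to line.

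The graph is \emph{strongly connected} if every $v\Lambda w$ is nonempty. Then every $\Lambda^pv$ is nonempty, and there are $\rho\in(0,\infty)^k$ and numbers $y_v>0$ such that
\begin{equation}\label{eq:PF}
\sum_{\lambda\in\Lambda^pv}y_{r(\lambda)}=\rho^py_v;
\end{equation}
see \cite[Lemma~2.1 and Corollary~4.2]{HLRS}, applied to the opposite graph. In particular $C^{-1}\rho^p\le|\Lambda^p|\le C\rho^p$.

We call $\Lambda$ \emph{admissible} if it is strongly connected and aperiodic. For strongly connected graphs, aperiodicity means that the shifts $\sigma^p$ on the infinite-path space are all distinct \cite[\S5]{HLRS}. The algebra of an admissible graph is simple, nuclear and satisfies the UCT \cite{KP}, and it is purely infinite \cite[Proposition~8.8]{Si}.

Choose an infinite path $x_v$ with range $v$ for each vertex $v$. Let $H$ have an orthonormal basis indexed by the triples $(\lambda\sigma^q(x_v),d(\lambda)-q,v)$. There is a representation $\pi_0$ of $C^*(\Lambda)$ on $H$ in which $s_\mu$ sends $(x,m,v)$ to $(\mu x,m+d(\mu),v)$ if $s(\mu)=r(x)$, and to $0$ otherwise. The vectors $\delta_\lambda=(\lambda x_{s(\lambda)},d(\lambda),s(\lambda))$ are orthonormal, and $\pi_0(s_\mu)\delta_\lambda=\delta_{\mu\lambda}$ when $s(\mu)=r(\lambda)$.

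\subsection{Filtrations}
A \emph{filtration} of a unital $C^*$-algebra $B$ is an increasing sequence of closed self-adjoint subspaces $B_n$ with dense union such that $1\in B_0$ and $B_nB_m\subset B_{n+m}$. For real $n$ we read $B_n$ as $B_{\lfloor n\rfloor}$. A graph algebra $A=C^*(\Lambda)$ always has the filtration
\[
A_n=\lsp\{s_\mu s_\nu^*:d(\mu),d(\nu)\le n\one\}.
\]
For a finite rectangular matrix $b$ over $B$, let $E_n(b)$ be its distance in operator norm from the matrices over $B_n$. For integers $R\ge3$ put
\[
N_R(b)=\|b\|+\sum_{0\le n<R}E_n(b).
\]
We have $E_n(b)\le N_R(b)/(n+1)$ for $n<R$ and $N_R(b)\le(R+1)\|b\|$. If $b$ has entries in $B_n$, then $N_R(b)\le(n+1)\|b\|$. Multiplying approximants gives $E_{2n}(ab)\le2E_n(a)\|b\|+6\|a\|E_n(b)$, and hence
\begin{equation}\label{eq:Leibniz}
N_R(ab)\le C\big(N_R(a)\|b\|+\|a\|N_R(b)\big),\qquad N_R(b^r)\le r^C\|b\|^{r-1}N_R(b).
\end{equation}
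The second inequality follows from the first by repeatedly halving $r$.

\begin{definition}
An element $b$ is \emph{$\alpha$-H\"older} if $E_n(b)=O(n^{-\alpha})$, and \emph{almost Lipschitz} if it is $\alpha$-H\"older for all $\alpha<1$. It is \emph{log-Lipschitz} if $E_n(b)=O(n^{-1}\log^cn)$ for some $c$, and \emph{summable} if $\sum_nE_n(b)<\infty$. A homomorphism $\varphi:C^*(\Lambda)\to B$ has one of these properties if every element of $\varphi(\Gg)$ does.
\end{definition}

So $b$ is almost Lipschitz, log-Lipschitz or summable exactly when $N_R(b)$ is $R^{o(1)}$, at most a power of $\log R$ for large $R$, or bounded, respectively.

\subsection{Intertwiners}
Let $\pi_1,\pi_2$ be unital representations of $C^*(\Lambda)$ on Hilbert $B$-modules. For an adjointable operator $y$ from the first module to the second, put
\[
\Theta^p(y)=\sum_{\lambda\in\Lambda^p}\pi_2(s_\lambda)y\pi_1(s_\lambda)^*.
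\]
The maps $\Theta^p$ are contractive, preserve adjoints, and satisfy $\Theta^p\Theta^q=\Theta^{p+q}$. Their values are \emph{vertex-preserving}, meaning that they intertwine $\pi_1(s_v)$ and $\pi_2(s_v)$ for every $v$. On vertex-preserving operators $\Theta^p$ is multiplicative, and
\begin{equation}\label{eq:intertwine}
\pi_2(s_\lambda)y=\Theta^{d(\lambda)}(y)\pi_1(s_\lambda),\qquad y\pi_1(s_\lambda)^*=\pi_2(s_\lambda)^*\Theta^{d(\lambda)}(y).
\end{equation}
Suppose that $w$ is a vertex-preserving contraction and that the $\Theta^p(w)$ for $p\in I_{2L}$ have mutually orthogonal ranges. Then $Z=L^{-k/2}\sum_{p\in I_L}\Theta^p(w)$ satisfies
\begin{equation}\label{eq:average}
Z^*Z=L^{-k}\sum_{p\in I_L}\Theta^p(w^*w),\qquad\|\Theta^q(Z)-Z\|^2\le2k|q|/L\quad\text{for }|q|\le L.
\end{equation}

\section{Long products}\label{sec:products}

If we approximate each factor in a product of length $n$ separately, the degree we need is quadratic in $n$. We require estimates which are almost linear.

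\begin{lemma}\label{lem:products}
There is an absolute constant $C\geq 1$ with the following properties. Let $x=x_1\cdots x_n$ be a product of contractive matrices over $B$, and let $K\ge1$.
\begin{itemize}
\item[(1)] If $m\geq2$ is a power of $2$, and $N_{m+1}(x_i)\le K$ and $E_m(x_i)\le\varepsilon$ for all $i$, then $E_M(x)\le3n\varepsilon+\exp((CnK-M)/m)$ for all $M$.
\item[(2)] If $N_R(x_i)\le K$ for all $i$, then $N_R(x)\le CnK\log^2R$.
\end{itemize}
\end{lemma}

\begin{proof}
(1) Fix a factor $x_i$, and choose contractions $y_j$ over $B_{2^j}$ with $\|x_i-y_j\|\le3E_{2^j}(x_i)$. Write $m=2^J$, and let $D$ be the smaller of $m$ and the least power of $2$ exceeding $100K$. For $D<2^j\le m$ put $b_j=y_j-y_{j-1}$ and $a_j=4\|b_j\|$. Then $a_j\le1/2$ and $\sum_j2^ja_j\le CK$. Define
\[
F_i(z)=z^D\prod_j\big(1-a_j+a_jz^{2^j}\big)\Big(y_J-\sum_j\big(1-z^{2^j}\big)^2b_j\Big).
\]
The coefficient of $z^r$ in this polynomial has entries in $B_r$, and $F_i(1)=y_J$.

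For $|z|=1$ let $w=\sum_j|1-z^{2^j}|^2\|b_j\|$. Since $|1-a+a\zeta|^2=1-a(1-a)|1-\zeta|^2$ when $|\zeta|=1$, we have $\|F_i(z)\|\le e^{-w}(1+w)\le1$. Let $t=e^{1/m}$. For $|z|\le t$ we have $|z^D|,|z^{2^j}|\le e$, and $\sum_j a_j\le C$, so $\|F_i'(z)\|\le CK$. Thus $\|F_i(z)\|\le1+CK/m$ for $|z|=t$.

Now $F=F_1\cdots F_n$ also has its $r$th coefficient over $B_r$, and $\|F(1)-x\|\le3n\varepsilon$. Consider
\[
t^{-M-1}\int_0^{2\pi}F(te^{i\theta})\,e^{-i(M+1)\theta}\sum_{a\in\ZZ}t^{-|a|}e^{-ia\theta}\,\frac{d\theta}{2\pi}.
\]
The sum is a Poisson kernel, so this matrix has norm at most $t^{-M}e^{CnK/m}$. It is a linear combination of the coefficients of $F$, in which the $r$th has weight $1$ for every $r>M$. So it differs from $F(1)$ by a matrix over $B_M$.

(2) Let $C$ be as in (1). For $4CnK\log R\le M<R$, apply (1) with $M/(4\log R)<m\le M/(2\log R)$ and $\varepsilon=K/m$. This gives $E_M(x)\le12nK(\log R)/M+1/R$. For smaller $M$ use $E_M(x)\le1$. Now sum over $M$ and enlarge $C$.
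\end{proof}

Call a matrix over $A=C^*(\Lambda)$ \emph{elementary} if it is a scalar contraction, or a direct sum of copies of $1$ and of submatrices of the rows $S_{e_i}$, or the adjoint of such a sum. By the factorisation property,
\begin{equation}\label{eq:step}
S_p^*S_{p+e_i}=\bigoplus_{\lambda\in\Lambda^p}(s_\mu)_{\mu\in s(\lambda)\Lambda^{e_i}}.
\end{equation}
Hence $S_p$ is a product of at most $k|p|$ elementary matrices when $p\ne0$, and $S_p^*S_q$ is a product of at most $k|p-q|$ when $p\ne q$.

\begin{lemma}\label{lem:factor}
For $n\geq1$, every matrix $a$ over $A_n$ is $3^{k/2}\|a\|$ times a product of at most $Cn$ elementary matrices.
\end{lemma}

\begin{proof}
Suppose first that $a\in A_n$. Write $a=\sum_{|h|\le n}a_h$, where $a_h$ has gauge degree $h$. Let $I=n\one+I_{3n}$ and $J=2n\one+I_n$. The scalar matrix $c$ with entries $c_{\mu\nu}=\langle\pi_0(a)\delta_\nu,\delta_\mu\rangle$, for $d(\mu)\in I$ and $d(\nu)\in J$, has norm at most $\|a\|$. Since $p,q\ge n\one$ for $p\in I$ and $q\in J$, the Cuntz--Krieger relations give $a_{p-q}=\sum_{\mu\in\Lambda^p,\nu\in\Lambda^q}c_{\mu\nu}s_\mu s_\nu^*$. As $J+h\subset I$ for $|h|\le n$, we obtain
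\[
a=|J|^{-1}\sum_{p\in I,\,q\in J}a_{p-q}=3^{k/2}\,X_I\,c\,X_J^*,\qquad\text{where }X_I=|I|^{-1/2}(S_p)_{p\in I}.
\]
Here $X_I$ is a scalar unit row times $\bigoplus_{p\in I}S_p$, so it is a product of at most $Cn$ elementary matrices, and so is $X_J$. For a matrix $a$, use the same formula with $X_I$ and $X_J$ amplified.
\end{proof}

\begin{prop}\label{prop:homs}
Let $\varphi,\psi:A\to B$ be unital homomorphisms, and let $a$ be a matrix over $A$. With constants $C$ depending only on $\Lambda$:
\begin{itemize}
\item[(1)] $N_R(\varphi(a))\le C(\log^2R)\,N_R(a)\max_{g\in\Gg}N_R(\varphi(g))$;
\item[(2)] $\|\varphi(a)-\psi(a)\|\le C(\|\varphi-\psi\|_\Gg+1/R)N_R(a)$;
\item[(3)] if $\varphi$ is summable, there is $K$ such that $E_{Kn}(\varphi(x))\to0$ as $n\to\infty$, uniformly over products $x$ of $n$ elementary matrices.
\end{itemize}
\end{prop}

\begin{proof}
Taking differences of approximants, write $a=\sum_{2^j<R}a_j+a'$ with $a_j$ over $A_{2^j}$ and $\sum_j2^j\|a_j\|+R\|a'\|\le CN_R(a)$. Apply Lemma~\ref{lem:factor} to each $a_j$. Then (1) follows from Lemma~\ref{lem:products}(2), and (2) follows by telescoping.

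For (3), the images of elementary matrices have uniformly bounded $N_R$, say by $K_0\geq1$, and they satisfy $E_m=o(1/m)$ uniformly. Fix $\eta>0$, and apply Lemma~\ref{lem:products}(1) with $\eta n/2<m\le\eta n$ and $M=\lfloor2CK_0n\rfloor$. The upper limit of $E_M(\varphi(x))$ is at most $e^{-1/\eta}$, and $\eta$ is arbitrary.
\end{proof}

By (1), composites of log-Lipschitz homomorphisms are log-Lipschitz, and almost Lipschitz homomorphisms preserve almost Lipschitz elements.

\section{Aperiodicity with estimates}\label{sec:markers}

\begin{lemma}\label{lem:marker}
Let $\Lambda$ be admissible and $L\ge2$. There is a path $\tau$ with $|d(\tau)|\le CL\log L$ such that $s_{\beta\tau}^*s_{\beta'\tau}=0$ for all distinct $\beta,\beta'\in\Lambda r(\tau)$ of degree at most $L\one$.
\end{lemma}

\begin{proof}
Call $h\in\ZZ^k$ a \emph{period} of a path $\tau$ if $\tau(p,q)=\tau(p+h,q+h)$ whenever both sides are defined. If $\beta\ne\beta'$ and $\MCE(\beta\tau,\beta'\tau)$ is nonempty, then $d(\beta)-d(\beta')$ is a nonzero period of $\tau$. So we need a short path with no period $h$ such that $0<|h|\le L$.

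Fix such an $h$. By aperiodicity, some infinite path has two different edges of the same colour at positions which differ by $h$. Cut out a subpath of degree $(L+1)\one$ containing both, and extend it by degree $2kL\one$ at each end to get a path $\kappa_h$. We claim that $h$ is not a sum of periods of $\kappa_h$ of norm at most $L$. If it were, then by the Steinitz lemma \cite{GS} we could order the summands so that all partial sums had norm at most $2kL$. Translating the first edge by the partial sums would then show that the two edges are equal.

Put $G_0=\ZZ^k$. While $G_a\ne0$, choose $h_a\in G_a$ with $0<|h_a|\le L$, and let $G_{a+1}$ be generated by those periods of $\kappa_{h_a}$ which lie in $G_a$ and have norm at most $L$. By the claim, $G_{a+1}\ne G_a$. So each step lowers the rank or at least doubles the covolume of $G_a$ in its real span. These covolumes lie between $1$ and $(\sqrt kL)^k$, so we reach $0$ in at most $C\log L$ steps.

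Join the paths $\kappa_{h_a}$ by paths of bounded degree to get $\tau$. A period of $\tau$ of norm at most $L$ is a period of every $\kappa_{h_a}$. It therefore lies in every $G_a$, and is $0$.
\end{proof}

\section{An algebra of controlled sequences}\label{sec:F}

Until the end of \S\ref{sec:dense}, $\Lambda$ is admissible, $A=C^*(\Lambda)$, and $B$ is a filtered, unital, purely infinite simple $C^*$-algebra. For positive sequences we write $a_j\lesssim b_j$ if there is $c$ such that $a_j\le j^cb_j$ for all large $j$.

Let $H'=L^2(\RR^k)\otimes\bigwedge\CC^k$, and let $T_p$ be translation by $p$ on $H'$. Define $\pi$ on $\Hh=H\otimes H'\otimes\ell^2(\NN)$ by $\pi(s_\lambda)=\pi_0(s_\lambda)\otimes T_{d(\lambda)}\otimes1$. We view $\pi$ as a representation on the Hilbert module $\Hh\otimes B$, and a unital homomorphism $\varphi:A\to B$ as a representation on the module $B$. We call the summands given by the basis of $\ell^2(\NN)$ \emph{slots}, and we identify $H\otimes H'$ with the first slot.

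An operator between any of these modules has \emph{size at most $r$} if it is a matrix over $B_r$ supported on a subspace of $\Hh$ of dimension at most $2^r$. Sums and products of operators of sizes $r$ and $r'$ have size at most $r+r'+1$. For operators on $\Hh\otimes B$, the map $\Theta^p$ increases size by at most $C(|p|+1)$.

\begin{definition}
A bounded sequence $(y_j)$ of vertex-preserving operators is \emph{controlled} if
\begin{itemize}
\item[(1)] $y_j$ is within $o(1)$ of an operator of size $\lesssim2^j$, and
\item[(2)] $\max_{|p|\le m_j}\|\Theta^p(y_j)-y_j\|\to0$ for some $m_j\gtrsim2^j$.
\end{itemize}
Let $\Ff_0$ be the $*$-algebra of bounded sequences of vertex-preserving operators $y_j\in\Kk(\Hh)\otimes B$ which have size $\lesssim2^j$ and satisfy $\|\Theta^{e_i}(y_j)-y_j\|\lesssim2^{-j}$ for each $i$. Let $\Ff$ be the closure of $\Ff_0$ in the $C^*$-algebra of bounded sequences modulo null sequences.
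\end{definition}

Products and adjoints of controlled sequences are controlled, and elements of $\Ff_0$ are controlled. Conversely, every controlled sequence on $\Hh\otimes B$ defines an element of $\Ff$: take the approximants in (1), and average their images under $\Theta^p$ over $p\in I_m$, where $m=\min(m_j,2^j)$.

Operators on $\bigwedge\CC^k$ and bounded sequences of operators on $\ell^2(\NN)$ are multipliers of $\Ff$. The \emph{shift} $(y_j)\mapsto(y_{j+1})$ is an automorphism of $\Ff$. We write $\Ff^\flat\supset\Ff$ for the algebra obtained from the trivial filtration $B_n=B$. For that filtration every homomorphism is log-Lipschitz.

Let $\varphi:A\to B$ be a unital homomorphism. Then $w=\sum_v\delta_v\otimes\varphi(s_v)$ is an isometry of $B$ into $H\otimes B$. The operators $\Theta^p(w)=\sum_{\lambda\in\Lambda^p}\delta_\lambda\otimes\varphi(s_\lambda)^*$, formed with $\varphi$ and $\pi_0$, have orthogonal ranges. So
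\[
v_L^\varphi=L^{-k/2}\sum_{p\in I_L}\Theta^p(w)
\]
is an isometry to which \eqref{eq:average} applies. Put $L_j=j^22^j$ and $z_j=2j2^j\one$. Let $\xi_j\in H'$ be the unit vector proportional to the $0$-form $\exp(-\|x-z_j\|_2^2/(2\cdot4^j))$, and put $V_j^\varphi=v_{L_j}^\varphi\otimes\xi_j$.

Suppose that $\varphi$ is log-Lipschitz. The column $v_L^\varphi$ is the image under $\varphi$ of a contraction over $A_L$. So Proposition~\ref{prop:homs}(1) shows that $v_L^\varphi$ is within $o(1)$ of an operator of size $\lesssim2^j$, uniformly for $L\le L_j$. With \eqref{eq:average}, this shows that $V^\varphi$ is controlled. Hence $P^\varphi=V^\varphi V^{\varphi*}$ is a projection in $\Ff$.

Call a projection in $\Ff$ or $\Ff^\flat$ \emph{large} if every positive element of that algebra is Cuntz subequivalent to it. Using the slots, we see that a large projection is full and properly infinite.

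\begin{lemma}\label{lem:large}
\textup{(1)} There is a projection $f\in\Ff$ which is large in both $\Ff$ and $\Ff^\flat$.

\textup{(2)} If $\varphi$ is log-Lipschitz, then $P^\varphi$ is large in $\Ff$.
\end{lemma}

\begin{proof}
Take a row of two isometries in $B$ with orthogonal ranges, approximate it by a row $x$ over some $B_n$, and pass to $x(x^*x)^{-1/2}$. By the binomial series, this gives two summable isometries with orthogonal ranges. Their words of length $N$ form a row $t=(t_a)$ of $2^N$ isometries with orthogonal ranges, and $N_R(t)\le CN\log^2R$ by Lemma~\ref{lem:products}.

Fix $y\in\Ff_0$. We work at index $j$, with $L=2^j$. Let $X\subset\Hh$ be a subspace of dimension at most $2^r$, with $r\lesssim2^j$, which supports $y_j$. Let $Q$ be the projection onto the span of the spaces $\pi(s_\lambda)^*X$ for $d(\lambda)\in I_L$. Then $Q$ is vertex-preserving, it has rank at most $2^N$ with $N\lesssim2^j$, and
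\begin{equation}\label{eq:Q}
\Theta^p(Q)=1\text{ on $X$ for all }p\in I_L.
\end{equation}
Choose an orthonormal basis $\eta_a$ of $Q\Hh$ with $\eta_a\in\pi(s_{v(a)})\Hh$ for vertices $v(a)$. Define a scalar operator by
\[
Y\eta=L^{-k/2}\sum_{d(\lambda)\in I_L}\sum_a\langle\eta,\pi(s_\lambda)\eta_a\rangle\,\epsilon_\lambda\otimes\epsilon_a,
\]
where the $\epsilon$ are standard basis vectors. Then $Y^*Y=L^{-k}\sum_{p\in I_L}\Theta^p(Q)\le1$.

(1) For a unit vector $\zeta\in H'\otimes\ell^2(\NN)$, put $w=\sum_a|\delta_{v(a)}\otimes\zeta\rangle\langle\eta_a|\otimes t_a$. Then $w^*w=Q$, and the $\Theta^p(w)$ have orthogonal ranges. The operator $Z$ of \eqref{eq:average} is a scalar isometry times $(1\otimes t)Y$, so it is controlled, and $Z^*Zy=y$ by \eqref{eq:Q}. Its range lies in $X_\zeta\otimes B$, where $X_\zeta=\lsp\{\delta_\lambda\otimes T_{d(\lambda)}\zeta:d(\lambda)\in I_L\}$ does not depend on $y$.

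Take $\zeta_1,\zeta_2$ in different slots. Let $Q_0$ be constructed like $Q$ from the space $X_{\zeta_1}+X_{\zeta_2}$, and put $h=L^{-k}\sum_{p\in I_L}\Theta^p(Q_0)$. Then $h$ is a positive contraction in $\Ff_0$ which is the identity on $X_{\zeta_1}+X_{\zeta_2}$. Construct $Z$ from $y=h$ and $\zeta_1$, and put $x=Zh^{1/2}$. Then $x^*x=h$ and $hx=x$. So, as in \cite{BC}, $V=x+(1-h)^{1/2}$ is an isometry, and $f=1-VV^*$ is a projection in $\Ff$.

Now let $y\in\Ff_0$ be arbitrary, construct $Z$ from $y$ and $\zeta_2$, and put $z=Zy$. Then $hz=z$ and $x^*z=0$, so $V^*z=0$ and $y^*y=z^*fz$. The elements $y^*y$ are dense in the positive cone, so $f$ is large in $\Ff$. The last step applies equally to the trivial filtration.

(2) Take $\tau$ from Lemma~\ref{lem:marker} for the parameter $3L$, and take paths $\alpha_v\in v\Lambda r(\tau)$ of bounded degree. Since $B$ is purely infinite and simple, there is an isometry $b\in B$ with $bb^*\le\varphi(s_{s(\tau)})$. We choose $b$ from a finite set independent of $j$. Define $w:\Hh\otimes B\to B$ by
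\[
w=\sum_a\varphi(s_{\alpha_{v(a)}\tau})\,b\,t_a\langle\eta_a|.
\]
Let $j$ be large, and let $\lambda,\lambda'$ have degrees in $I_{2L}$ and sources $v(a),v(a')$. Then
\[
t_a^*b^*\varphi(s_{\lambda\alpha_{v(a)}\tau}^*s_{\lambda'\alpha_{v(a')}\tau})\,b\,t_{a'}
\]
equals $1$ if $(\lambda,a)=(\lambda',a')$, and equals $0$ otherwise. So $w^*w=Q$, and \eqref{eq:average} applies.

The resulting $Z$ is the product of the row $(\varphi(s_{\beta\tau}))_{d(\beta)\le3L\one}$, the matrix $1\otimes bt$, and the contraction obtained from $Y$ by relabelling $(\lambda,a)$ as $(\lambda\alpha_{v(a)},a)$. The row is the image of a contraction over $A_{CL\log L}$, so $Z$ is controlled by Proposition~\ref{prop:homs}(1). Finally, $z=V^\varphi Zy$ belongs to $\Ff$ and satisfies $y^*y=z^*P^\varphi z$.
\end{proof}

We shall use the following theorem of Cuntz \cite{Cu}; see \cite[Proposition~4.1.4]{Ro2}. If a $C^*$-algebra contains a full properly infinite projection, then every class in its $K_0$-group contains such a projection, and any two in the same class are Murray--von Neumann equivalent.

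\section{The class of a homomorphism}\label{sec:index}

Let $\Sigma$ be the even/odd grading operator on $\bigwedge\CC^k$, and put $\Pi=(1-\Sigma)/2$. Call a self-adjoint $y$ a \emph{cycle} if $\|(\Pi+y)^2-(\Pi+y)\|\le1/100$, and let $\chi$ be the indicator function of $(1/2,\infty)$. A cycle $y\in\Ff$ has a difference class
\[
\langle y\rangle=[\chi(\Pi+y)]-[\Pi]\in K_0(\Ff).
\]
Cycles within $1/10$ of each other have the same class, classes add for cycles in different slots, and permuting the slots does not change the class.

\begin{lemma}\label{lem:chain}
Let $y_{j,0},\dots,y_{j,N_j}$ be cycles in the first slot, with $N_j\lesssim2^j$ and $\|y_{j,i+1}-y_{j,i}\|\le1/10$. Suppose that the sequences $(y_{j,i})_j$ are controlled uniformly in $i$. Then $\langle(y_{j,0})_j\rangle=\langle(y_{j,N_j})_j\rangle$.
\end{lemma}

\begin{proof}
Using one slot for each summand, put $y_j=\bigoplus_{i<N_j}y_{j,i}$ and $y'_j=\bigoplus_{i<N_j}y_{j,i+1}$. These sequences are controlled and within $1/10$ of each other, so $\langle y\rangle=\langle y'\rangle$. But $y_j\oplus y_{j,N_j}$ and $y_{j,0}\oplus y'_j$ differ by a permutation of the slots.
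\end{proof}

Let $b_i$ be exterior multiplication by $e_i$. For $1\le\kappa\le m$ and $z\in\RR^k$, consider the Bott--Dirac operator
\[
D=D(\kappa,m,z)=\sum_i\kappa(b_i-b_i^*)\partial_i+m^{-1}(b_i+b_i^*)(x_i-z_i)
\]
on $H'$ (see \cite{HKT}). It is self-adjoint and anticommutes with $\Sigma$, and
\begin{equation}\label{eq:oscillator}
D^2=-\kappa^2\Delta+m^{-2}\|x-z\|_2^2+\frac\kappa m\Big(2\sum_ib_ib_i^*-k\Big).
\end{equation}
So $D^2$ has eigenvalues $2\kappa n/m$ for $n\in\NN$, with multiplicities at most $C(n+1)^{k-1}$. Its kernel is spanned by the $0$-form $\exp(-\|x-z\|_2^2/(2\kappa m))$.

Put $F=(\Sigma+D)^{-1}=(\Sigma+D)(1+D^2)^{-1}$. Then $F$ is a compact self-adjoint contraction, and $\Pi+F$ is a projection. By \eqref{eq:oscillator}, the operators $\kappa\partial_iF$ and $m^{-1}(x_i-z_i)F$ have norm at most $C$. These facts and the resolvent identity give the following.
\begin{itemize}
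\item[(F1)] $\|T_pFT_p^*-F\|\le C|p|/m$.
\item[(F2)] $F$ is within $C/j$ of its compression to the box $|x-z|\le jm$, and within $1/j$ of an operator of rank at most $(Cj^2m)^k$.
\item[(F3)] If $\kappa=1$, then $\|[F,a]\|\le C\operatorname{Lip}(a)$ for bounded Lipschitz functions $a:\RR^k\to\Kk(H)\otimes B$.
\item[(F4)] The derivatives of $F$ with respect to $\log\kappa$, $\log m$ and $z/m$ have norm at most $C$.
\end{itemize}
For real $t\geq2$ we write $F_t$ for the operator $F$ with parameters $(1,2^t,2t2^t\one)$.

Call a vertex-preserving projection $P\in\Kk(H)\otimes B$ \emph{$\varepsilon$-flat} if $\|\Theta^{e_i}(P)-P\|\le\varepsilon$ for all $i$. Let $\widehat P(x)$ be the piecewise multilinear interpolation of $p\mapsto\Theta^p(P)$ on $[0,\infty)^k$, extended to $\RR^k$ by $\widehat P(x)=\widehat P(x\vee0)$. Then $\widehat P$ is $C\varepsilon$-Lipschitz and $\|\widehat P^2-\widehat P\|\le C\varepsilon$.

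If $\widehat P$ were a projection commuting with $F_t$, then $\Pi+\widehat PF_t\widehat P$ would be a projection. So by (F3) we can fix $\varepsilon>0$, depending only on $k$, such that
\[
y_t(P)=\widehat PF_t\widehat P
\]
is a cycle for every $\varepsilon$-flat $P$ and every $t$. Note that $\|y_t(P)-y_t(P')\|\le2\|P-P'\|$.

\begin{lemma}\label{lem:controlled}
Let $P_j$ be $\varepsilon$-flat projections which are within $o(1)$ of operators of size $\lesssim2^j$, and let $j\le t_j\le j+1$. Then $(y_{t_j}(P_j))_j$ is controlled, with estimates depending only on those for the $P_j$.
\end{lemma}

\begin{proof}
Write $t=t_j$. By (F2), up to $o(1)$ we may restrict $\widehat P_j$ to the box $[t2^t,3t2^t]^k$, and we may replace $F_t$ by an operator whose rank is polynomial in $2^j$. On the box, $\widehat P_j$ is a sum of tensors $\Theta^p(P_j)\otimes(\text{scalar function})$ with $|p|\lesssim2^j$. Replacing $P_j$ by its approximant now gives the size condition.

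For $x\ge q$ we have $\Theta^q(\widehat P_j(x-q))=\widehat P_j(x)$. So for $|q|\le2^j/j$, the operators $\Theta^q(\widehat P_j)$ and $\widehat P_j$ agree on the box. Now (F1) and (F2) give $\|\Theta^q(y_t(P_j))-y_t(P_j)\|\le C/j$.
\end{proof}

For a unital homomorphism $\varphi:A\to B$ put $P_L^\varphi=v_L^\varphi v_L^{\varphi*}$. By \eqref{eq:average} and the orthogonality of the summands of $v_L^\varphi$, we can fix $L_*$, depending only on $k$, such that $P_L^\varphi$ is $\varepsilon$-flat and $\|P_{L+1}^\varphi-P_L^\varphi\|\le1/20$ for all $L\ge L_*$. The fixed projection $P_{L_*}^\varphi$ is within $o(1)$ of operators of size $j$, so we can define
\[
[\varphi]=\big\langle(y_j(P_{L_*}^\varphi))_j\big\rangle\in K_0(\Ff).
\]
This definition requires no regularity of $\varphi$.

\begin{prop}\label{prop:class}
\begin{itemize}
\item[(1)] There is $\varepsilon_\Lambda>0$ such that $\|\varphi-\psi\|_\Gg<\varepsilon_\Lambda$ implies $[\varphi]=[\psi]$.
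\item[(2)] The class $[\varphi]$ is fixed by the shift.
\item[(3)] If $\varphi$ is log-Lipschitz, then $[\varphi]=[P^\varphi]$.
\end{itemize}
\end{prop}

\begin{proof}
For (1), choose $\varepsilon_\Lambda$ so small that $\|P_{L_*}^\varphi-P_{L_*}^\psi\|\le1/20$. For (2), apply Lemma~\ref{lem:chain} to $y_t(P_{L_*}^\varphi)$ as $t$ runs from $j$ to $j+1$; by (F4), $Cj$ steps suffice.

For (3), put $P_j=P_{L_j}^\varphi$. Lemmas~\ref{lem:chain} and~\ref{lem:controlled}, applied to the $P_L^\varphi$ with $L_*\le L\le L_j$, give $[\varphi]=\langle(y_j(P_j))_j\rangle$. By \eqref{eq:average}, $\widehat P_j-P_j\to0$ uniformly on $[j2^j,3j2^j]^k$. So $[\varphi]=\langle(P_j\otimes F_j)_j\rangle$ by (F2).

Next keep $m=2^j$ and $z=z_j$ fixed, and increase $\kappa$ from $1$ to $m$. The operators $P_j\otimes F$ are cycles, they are uniformly controlled by (F1) and (F2), and $Cj$ steps suffice by (F4). So Lemma~\ref{lem:chain} applies again.

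Finally, replace $D=D(m,m,z_j)$ by $tD$, and let $t$ run from $1$ to $\infty$. A translation and a dilation by $m$ conjugate $(\Sigma+tD)^{-1}$ to $(\Sigma+tD(1,1,0))^{-1}$. This is a fixed norm-continuous path of compact operators, ending at the projection onto the kernel. Under the conjugation, $T_p$ becomes $T_{p/m}$, so we again have uniformly controlled cycles. We conclude that $[\varphi]=\langle(P_j\otimes|\xi_j\rangle\langle\xi_j|)_j\rangle$. This cycle is the projection $P^\varphi$, which is orthogonal to $\Pi$, so its class is $[P^\varphi]$.
\end{proof}

\section{Existence and uniqueness with estimates}\label{sec:dense}

\begin{theorem}\label{thm:dense}
Let $\Lambda$ be an admissible $k$-graph, and let $B$ be a unital purely infinite simple $C^*$-algebra with any filtration. Then every unital homomorphism $\varphi:C^*(\Lambda)\to B$ is a point-norm limit of log-Lipschitz unital homomorphisms.
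\end{theorem}

\begin{proof}
By Lemma~\ref{lem:large}(1) and Cuntz's theorem, $[\varphi]=[P]$ for a full properly infinite projection $P\in\Ff$. Replacing $P$ by a nearby projection, we may assume that $P=\chi(y)$, where $y\in\Ff_0$ is self-adjoint and $\|y-y^2\|<1/8$. By Proposition~\ref{prop:class}(2), there is a partial isometry $u\in\Ff$ from $P$ to its shift.

We first choose good representatives. Call a bounded sequence $(z_j)$ of vertex-preserving operators \emph{tame} if $\|\Theta^{e_i}(z_j)-z_j\|\lesssim2^{-j}$, and if there is $c$ such that, for all large $j$ and all $r\ge2$, the operator $z_j$ is within $2^{-r}$ of one of size at most $(rj)^c2^j$. Tame sequences form a shift-invariant $*$-algebra containing $\Ff_0$. By the binomial series, this algebra is closed under $z\mapsto(1-z)^{-1/2}-1$ when $\limsup\|z_j\|<1$. So
\[
P_j=\chi(y_j)=y_j+(y_j-\tfrac12)\big((1-4(y_j-y_j^2))^{-1/2}-1\big)
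\]
is tame. Choose $u'\in\Ff_0$ close to $u$, and put
\[
z_j=P_{j+1}u_j'P_j,\qquad u_j=z_j\big(1-(P_j-z_j^*z_j)\big)^{-1/2}.
\]
Then $(u_j)$ is tame, and $u_j^*u_j=P_j$ and $u_ju_j^*=P_{j+1}$ for large $j$.

Next we compare $P$ with $\varphi$. Since $P$ dominates the projection $f$ of Lemma~\ref{lem:large}, it is large in $\Ff^\flat$. Applied to the trivial filtration, Lemma~\ref{lem:large}(2) and Proposition~\ref{prop:class}(3) show that $P^\varphi$ is large in $\Ff^\flat$ and has the same class there as $P$. So the two are equivalent in $\Ff^\flat$. Composing the equivalence with $V^\varphi$ and using \eqref{eq:intertwine}, we obtain $w_j:B\to\Hh\otimes B$ such that
\[
w_j^*w_j\to1,\qquad w_jw_j^*-P_j\to0,\qquad w_j^*\pi(g)w_j\to\varphi(g)\quad\text{for }g\in\Gg.
\]
Fix a large $J$. Approximate $w_J$ by an operator $w'$ of finite size, and put $w=P_Jw'(w'^*P_Jw')^{-1/2}$. Then $w$ is an isometry close to $w_J$, and $ww^*=P_J$. Moreover, $w$ is within $2^{-r}$ of an operator whose size is polynomial in $r$.

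For $j\ge J$ put $W_j=u_{j-1}\cdots u_Jw$ and $\varphi_j=W_j^*\pi(\cdot)W_j$. Since $W_jW_j^*=P_j$ asymptotically commutes with $\pi(A)$, the unital completely positive maps $\varphi_j$ are asymptotically multiplicative. For $g\in\Gg$, \eqref{eq:intertwine} gives
\[
\|\varphi_{j+1}(g)-\varphi_j(g)\|\le\|[\pi(g),u_j]\|\lesssim2^{-j}.
\]
So the $\varphi_j$ converge pointwise to a unital homomorphism $\varphi'$. By taking $J$ large and $w'$ close to $w_J$, we can make $\|\varphi'-\varphi\|_\Gg$ as small as we like.

Finally, approximate each factor of $W_j$ to within $4^{-j}$. The sizes of the approximants have sum $\lesssim2^j$. Thus $\varphi'(g)$ is at distance $\lesssim2^{-j}$ from $B_n$ for some $n\lesssim2^j$, and $\varphi'$ is log-Lipschitz.
\end{proof}

\begin{prop}\label{prop:unique}
Let $\varphi,\psi:A\to B$ be log-Lipschitz unital homomorphisms with $\|\varphi-\psi\|_\Gg<\varepsilon_\Lambda$. There are a constant $c$ and unitaries $U_j\in B$ such that, for all large $j$, all $R\ge2^j$ and all $g\in\Gg$,
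\begin{gather*}
\|\Ad U_j\circ\varphi-\psi\|_\Gg\le j^c2^{-j},\\
N_R(U_j)\le2^j\log^cR,\qquad N_R(U_j\varphi(g)U_j^*)\le\log^cR.
\end{gather*}
\end{prop}

\begin{proof}
Call a bounded sequence $(x_j)$ in $B$ \emph{moderate} if $N_R(x_j)\le2^j\log^cR$, and \emph{small} if $\|x_j\|\lesssim2^{-j}$ and $N_R(x_j)\le\log^cR$. In each case the bound is to hold for some $c$, all large $j$ and all $R\ge2^j$. By \eqref{eq:Leibniz}, a small sequence times a moderate one is small.

By Lemma~\ref{lem:large}(2) and Proposition~\ref{prop:class}, there is a partial isometry in $\Ff$ from $P^\varphi$ to $P^\psi$. Approximate it by $u'\in\Ff_0$. Then $V_j^{\psi*}u_j'V_j^\varphi$ is a controlled sequence in $B$ which is eventually within $1/50$ of unitaries. Choose $x_j\in B$ within $o(1)$ of it and of size $\lesssim2^j$. Choose $m_j$ with $2^j\lesssim m_j\le2^j$ such that $\Theta^p(x_j)-x_j\to0$ uniformly for $|p|\le m_j$; here $\Theta^p$ is formed with $\varphi$ and $\psi$. Put
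\[
y_j=m_j^{-k}\sum_{p\in I_{m_j}}\Theta^p(x_j).
\]
Then $y_j$ is vertex-preserving and is eventually within $1/10$ of a unitary.

By Proposition~\ref{prop:homs}(1) and \eqref{eq:Leibniz}, the sequences $\Theta^p(x_j)=\psi(S_p)(1\otimes x_j)\varphi(S_p)^*$ are moderate, uniformly for $|p|\le m_j$. Hence $y$ is moderate. Also $\Theta^{e_i}(y_j)-y_j$ is $m_j^{-1}$ times a difference of two averages of such elements, so it is small. By \eqref{eq:intertwine}, $\psi(g)y-y\varphi(g)$ and $\psi(g)^*y-y\varphi(g)^*$ are small.

Therefore $h=1-y^*y$ is moderate, has norm eventually less than $1/2$, and has small commutator with $\varphi(g)$. Expand $(1-h)^{-1/2}$ in its binomial series, and use $[h^r,\varphi(g)]=\sum_ah^a[h,\varphi(g)]h^{r-1-a}$ together with \eqref{eq:Leibniz}. We find that $(1-h)^{-1/2}$ is moderate and has small commutator with $\varphi(g)$. So $U=y(1-h)^{-1/2}$ is a moderate sequence of unitaries, and $U\varphi(g)U^*-\psi(g)$ is small.
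\end{proof}

\section{H\"older isomorphisms}\label{sec:iso}

\begin{theorem}\label{thm:iso}
Let $\Lambda$ and $\Gamma$ be admissible graphs, of any ranks. Every isomorphism $\Psi:C^*(\Lambda)\to C^*(\Gamma)$ is a point-norm limit of isomorphisms $f$ such that both $f$ and $f^{-1}$ are almost Lipschitz. More precisely, for each such $f$ there is $C$ such that the images of the generators under $f$ and $f^{-1}$ satisfy
\begin{equation}\label{eq:rate}
E_n\le n^{-1}\exp\big(C\sqrt{\log n}\,\log\log n\big)\quad\text{for all large }n.
\end{equation}
\end{theorem}

In the usual intertwining argument each tolerance is chosen as small as is convenient. We cannot do that, because the later unitaries would move the earlier errors to very high degree. The scales must increase slowly, and so we need the uniform estimates of Proposition~\ref{prop:unique}.

\begin{proof}
By Theorem~\ref{thm:dense}, we can choose a log-Lipschitz $\varphi$ close to $\Psi$, and then a log-Lipschitz $\psi$ close to $\Psi^{-1}$, so that Proposition~\ref{prop:unique} applies to the pairs $(\psi\varphi,\id)$ and $(\varphi\psi,\id)$. Fix a large even $n_0$. For $n\ge n_0$ let $\varphi_n$ be $\varphi$ for even $n$ and $\psi$ for odd $n$, and put $m_n=2^{n^2}$. For $n>n_0$ let $U_n$ be the unitary given by the proposition for $(\varphi_n\varphi_{n-1},\id)$ and $j=n^2$. Define
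\[
u_{n_0}=1,\qquad u_n=U_n\varphi_n(u_{n-1})^*,\qquad f_n=\Ad u_n\circ\varphi_n.
\]
Then $h_n:=f_nf_{n-1}$ equals $\Ad U_n\circ\varphi_n\varphi_{n-1}$.

Fix $R\geq m_{n_0}$, and consider only indices $n$ with $m_n\le R$. By Propositions~\ref{prop:homs}(1) and~\ref{prop:unique}, there is $c$, independent of $R$ and $n_0$, such that $\ell=\log^cR$ satisfies
\begin{gather*}
N_R(\varphi_n(a))\le\ell N_R(a),\qquad N_R(h_n(a))\le\ell N_R(a),\\
N_R(U_n)\le\ell m_n,\qquad\|h_n-\id\|_\Gg\le\ell/m_n.
\end{gather*}
We may assume that $\ell$ exceeds twice the constant in \eqref{eq:Leibniz}. Then induction gives $N_R(u_n)\le\ell^{2n}m_n$.

Let $g$ be a generator of the domain of $f_n$, and put $b=g-h_{n+1}(g)$. Then $\|b\|\le\ell/m_{n+1}$ and $N_R(b)\le C\ell$. Since $f_{n+2}h_{n+1}=h_{n+2}f_n$, we have
\begin{equation}\label{eq:recursion}
f_{n+2}(g)=f_{n+2}(b)+h_{n+2}(f_n(g)).
\end{equation}
By \eqref{eq:Leibniz} and the identity $m_{n+2}/m_{n+1}=2^{2n+3}$,
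\[
N_R(f_{n+2}(b))\le C\big(N_R(u_{n+2})\|b\|+\ell N_R(b)\big)\le\ell^{Cn}.
\]
Thus $N_R(f_{n+2}(g))\le\ell^{Cn}+\ell N_R(f_n(g))$. For even $n$ it follows that
\begin{equation}\label{eq:bound}
N_R(f_n(g))\le\ell^{Cn}\quad\text{whenever }m_n\le R,
\end{equation}
with $C$ independent of $n_0$. For odd $n$, this estimate and those below hold with an extra constant factor $m_{n_0+1}$, which comes from the first term.

Now take $R=m_{n+2}$, so that $\ell\le n^C$. From \eqref{eq:recursion}, \eqref{eq:bound} and Proposition~\ref{prop:homs}(2),
\[
\|f_{n+2}(g)-f_n(g)\|\le\|b\|+C\ell\,m_{n+2}^{-1}N_R(f_n(g))\le n^{Cn}2^{-n^2}.
\]
So the even and odd subsequences converge pointwise, to homomorphisms $f$ and $f'$. They are mutually inverse because $h_n\to\id$. We can make $\|f-\varphi\|_\Gg$ as small as we like by taking $n_0$ large.

Given a large $R$, choose $n$ even with $m_n\le R<m_{n+2}$. Then $n\le\sqrt{\log_2R}$ and $R/m_n\le2^{4n+4}$, so
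\[
E_R(f(g))\le R^{-1}N_R(f_n(g))+\|f(g)-f_n(g)\|\le R^{-1}(\log R)^{Cn}.
\]
This is \eqref{eq:rate}, and the same argument applies to $f'$.
\end{proof}

\section{Summable homomorphisms and the rank}\label{sec:rank}

A path in $\MCE(\mu,\nu)$ is determined by its final segment after $\mu$, and also by its final segment after $\nu$. We need a hypothesis which says that paths in disjoint sets of colours have far fewer common extensions than this could allow.

\begin{definition}
A strongly connected $k$-graph $\Lambda$ is \emph{nondegenerate} if there are $C,h>0$ such that
\[
|\MCE(\mu,\nu)|\le Ce^{-h|p+q|}\max(|\Lambda^p|,|\Lambda^q|)
\]
whenever $\mu\in\Lambda^p$, $\nu\in\Lambda^q$ and $p\wedge q=0$.
\end{definition}

\begin{example}\label{ex:nondeg}
A strongly connected graph is nondegenerate if each $\rho_i>1$ and the sets $\MCE(\mu,\nu)$ have bounded size. This covers cartesian products of admissible $1$-graphs, for which $|\MCE(\mu,\nu)|\le1$.

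Some such hypothesis is necessary for the next theorem. Consider the $2$-graph with one vertex, edges $a_1,a_2$ and $b_1,b_2$ of the two colours, and factorisations $a_ib_j=b_ia_j$. Its algebra maps onto $\Oo_2$ by sending both $s_{a_i}$ and $s_{b_i}$ to the $i$th generator.
\end{example}

\begin{theorem}\label{thm:rank}
Let $\Lambda$ be a nondegenerate $k$-graph, and let $\Gamma$ be any finite $l$-graph with no sources. If there is a summable unital homomorphism $\varphi:C^*(\Lambda)\to C^*(\Gamma)$, then $k\le l$.
\end{theorem}

The idea is that $\varphi(s_\lambda)$ has an average gauge degree in $\RR^l$, which depends linearly on $d(\lambda)$. If $k>l$, this linear map has a kernel. Along the kernel, long words have short approximations, and there are too many long words for that to be possible. Since $\varphi$ need not be surjective, we have no ergodicity with which to define the averages, and so we begin with two lemmas about operators.

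A \emph{pencil} on a nonzero Hilbert space is a $k$-tuple $V(\theta)$ of bounded self-adjoint operators which depends linearly on $\theta\in\RR^l$ and commutes for each fixed $\theta$. The first lemma is a variant of Chernoff's product formula \cite{Ch}.

\begin{lemma}\label{lem:Chernoff}
For $\theta$ near $0$ in $\RR^l$, let $T_1(\theta),\dots,T_k(\theta)$ be commuting isometries. Suppose that they are norm-differentiable at $0$, and write $T_i'(\theta)$ for the derivative at $0$ in the direction $\theta$. Suppose that the common fixed space $\Pp$ of the $T_i(0)$ is nonzero, and let $P$ be the projection onto it. Then $V_j(\theta)=-iPT_j'(\theta)P$ defines a pencil on $\Pp$, and
\[
T(\theta/N)^p\xi-e^{ip\cdot V(\theta)/N}\xi\to0\quad\text{as }N\to\infty,
\]
uniformly for $p\in\NN^k$ with $p/N$ bounded and for $(\theta,\xi)$ in compact subsets of $\RR^l\times\Pp$.
\end{lemma}

\begin{proof}
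Put $U_j=T_j(0)$. Differentiating $T_j^*T_j=1$ shows that $V_j(\theta)$ is self-adjoint. Differentiating $T_aT_j=T_jT_a$ gives $(1-U_a)T_j'\eta=(1-U_j)T_a'\eta$ for $\eta\in\Pp$. By the mean ergodic theorem the averages $n^{-1}\sum_{r<n}U_j^rT_j'\eta$ converge, and the last identity shows that the limit lies in $\Pp$. So the limit is $iV_j\eta$.

For fixed $n$ and $\eta\in\Pp$ we have $T_j(\theta/N)^n\eta=\eta+N^{-1}\sum_{r<n}U_j^rT_j'(\theta)\eta+o(1/N)$. Hence
\[
\limsup_{N\to\infty}\frac Nn\sup_{(\theta,\eta)}\big\|T_j(\theta/N)^n\eta-e^{inV_j(\theta)/N}\eta\big\|\to0\quad\text{as }n\to\infty,
\]
where the supremum is over any fixed compact set. Telescoping in blocks of length $n$ along the vectors $\eta=e^{itV_j(\theta)}\xi$ gives the result for $p\in\NN e_j$. We can apply this for the different $j$ in any order. So the $V_j(\theta)$ commute, and the general case follows.
\end{proof}

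\begin{lemma}\label{lem:drift}
For every pencil $V$ there is a linear map $\mathsf v:\RR^k\to\RR^l$ with the following property. For all $\varepsilon,T>0$ there are a unit vector $\xi$, $\theta_0\in\RR^l$ and $a\in\RR^k$ such that
\[
\big\|e^{ic\cdot V(\theta_0+\theta)}\xi-e^{i(a\cdot c+\theta\cdot\mathsf vc)}\xi\big\|\le\varepsilon\quad\text{for }c\in[0,T]^k\text{ and }|\theta|\le T.
\]
\end{lemma}

\begin{proof}
We use induction on the number of $j\le l$ for which $V(e_j)$ is not a tuple of scalars. If there are none, the result is trivial. Otherwise fix such a $j$.

For fixed $\theta_0$ and $a$, the operators in the conclusion are norm-continuous in $(c,\theta)$, which ranges over a compact set. So it suffices to prove the conclusion in an ultrapower of the Hilbert space. We may therefore assume that $V(e_j)$ has a joint eigenvalue $a_0$. Let $P$ be the projection onto the eigenspace.

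Consider the commuting unitaries $\exp(i\kappa(V(e_j+\theta)-a_0))$. For small $\kappa>0$, their common fixed space at $\theta=0$ is the range of $P$. Lemma~\ref{lem:Chernoff} shows that $V'=PVP$ is a pencil. Taking $p=\lfloor Nc/\kappa\rfloor$, it also shows that for $\xi=P\xi$,
\[
e^{ic\cdot(V(Ne_j+\theta)-Na_0)}\xi\to e^{ic\cdot V'(\theta)}\xi,
\]
uniformly for bounded $c\geq0$ and bounded $\theta$. Now $V'(e_j)$ is scalar, and the scalar directions of $V$ remain scalar for $V'$. So the inductive hypothesis gives a map $\mathsf v$ for $V'$. The same map works for $V$, with $\theta_0$ and $a$ replaced by $\theta_0+Ne_j$ and $a+Na_0$ for a large $N$.
\end{proof}

Now let $\varphi$ be as in the theorem. Put $B=C^*(\Gamma)$ and $t_\lambda=\varphi(s_\lambda)$, and for the rest of this section write $S_p$ for the row $(t_\lambda)_{\lambda\in\Lambda^p}$. Let $B'$ be the commutant in $B$ of the $t_v$. Then $\Theta^p(b)=\sum_{\lambda\in\Lambda^p}t_\lambda bt_\lambda^*$ is an endomorphism of $B'$. By \eqref{eq:PF}, the maps
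\[
\Phi^p(b)=\rho^{-p}\sum_{\lambda\in\Lambda^p}\frac{y_{r(\lambda)}}{y_{s(\lambda)}}\,t_\lambda^*bt_\lambda
\]
form a semigroup of unital completely positive maps of $B$ into $B'$. They satisfy $\Phi^p(\Theta^p(a)^*b\,\Theta^p(a))=a^*\Phi^p(b)a$ for $a\in B'$.

Call a state $\omega$ of $B$ \emph{invariant} if $\omega\circ\Phi^p=\omega$ for all $p$. Invariant states exist by the Markov--Kakutani theorem. They are $\Theta$-invariant on $B'$, and for $\nu,\nu'\in\Lambda^p$ they satisfy
\begin{equation}\label{eq:state}
\omega(t_\nu bt_{\nu'}^*)=\delta_{\nu,\nu'}\,\rho^{-p}\frac{y_{r(\nu)}}{y_{s(\nu)}}\,\omega(t_{s(\nu)}bt_{s(\nu)}).
\end{equation}
We write $\|b\|_\omega=\omega(b^*b)^{1/2}$.

Let $\gamma_\theta$, for $\theta\in\RR^l$, be the gauge action on $B$. A summable element is a sum of elements $b_j\in B_{2^j}$ with $\sum_j2^j\|b_j\|<\infty$. So by Bernstein's inequality, $\theta\mapsto\gamma_\theta(t_\lambda)$ is continuously differentiable. For small $\theta$, let $w(\theta)$ be the unitary part of $\sum_v\gamma_\theta(t_v)t_v$. Then $\beta_\theta=\Ad w(\theta)^*\circ\gamma_\theta$ fixes each $t_v$, and $\|w(\theta)-1\|\le C|\theta|$. The elements $u_p(\theta)=\beta_\theta(S_p)S_p^*$ are unitaries in $B'$, they are differentiable at $\theta=0$, and
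\begin{equation}\label{eq:cocycle}
\beta_\theta(S_p)=u_p(\theta)S_p,\qquad u_{p+q}(\theta)=u_p(\theta)\Theta^p(u_q(\theta)).
\end{equation}

\begin{lemma}\label{lem:state}
There is a linear map $\mathsf v:\RR^k\to\RR^l$ with the following property. For all $\varepsilon>0$ and $T\geq2$ there are an invariant state $\omega$, $\theta_0\in\RR^l$ and $a\in\RR^k$ such that
\[
\limsup_{N\to\infty}\ \sup_{|p|\le2N,\ |\theta|\le T}\big\|u_p((\theta_0+\theta)/N)-e^{i(a\cdot p+\theta\cdot\mathsf vp)/N}\big\|_\omega\le\varepsilon.
\]
\end{lemma}

\begin{proof}
Take an invariant state $\omega_0$, and work in the GNS space of its restriction to $B'$, with cyclic vector $\Omega$. The maps $U_p:b\Omega\mapsto\Theta^p(b)\Omega$ are isometries which fix $\Omega$. By \eqref{eq:cocycle}, $T(\theta)^p=u_p(\theta)U_p$ is a semigroup of isometries. For $\xi$ in the fixed space $\Pp$ of the $U_p$ we have $T(\theta)^p\xi=u_p(\theta)\xi$. So Lemmas~\ref{lem:Chernoff} and~\ref{lem:drift} give the estimate for the state $\omega(b)=\langle\Phi^0(b)\xi,\xi\rangle$ defined by some unit vector $\xi\in\Pp$.

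To see that $\omega$ is invariant, approximate $\xi$ by $x\Omega$ with $x\in B'$. Then $\xi=U_p\xi$ is approximated equally well by $\Theta^p(x)\Omega$. Since
\[
\omega_0(\Theta^p(x)^*\Phi^0(b)\Theta^p(x))=\omega_0(x^*\Phi^p(b)x),
\]
passing to the limit gives $\omega(b)=\omega(\Phi^p(b))$.
\end{proof}

For a matrix $X$ over $B$ with columns indexed by $\Lambda^q$, put $\|X\|_2^2=\omega(S_qX^*XS_q^*)$. Then
\begin{equation}\label{eq:2norm}
\|YX\|_2\le\|Y\|\,\|X\|_2,\qquad\|XS_q^*S_{q'}\|_2=\|X\|_2,\qquad\|S_p^*S_q\|_2=1.
\end{equation}

\begin{lemma}\label{lem:count}
There are $\eta,c_0>0$, depending only on $\Lambda$, with the following property. Let $\omega$ be invariant and $m,n\in\NN^k$. Suppose that $\|Y-S_m^*S_n\|_2\le\eta$ for a matrix $Y$ with entries in a subspace $\Vv\subset B$. Then $\dim\Vv\ge c_0e^{h|m-n|}$.
\end{lemma}

\begin{proof}
By \eqref{eq:state}, $\|X\|_2^2$ is comparable to $\rho^{-n}\sum_{\mu,\nu}\|X_{\mu\nu}t_{s(\nu)}\|_\omega^2$, with constants depending only on $\Lambda$. Let $P$ be the projection of $L^2(B,\omega)$ onto $\sum_v\Vv t_v$, which has rank at most $|\Lambda^0|\dim\Vv$. If $\eta$ is small enough, then
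\begin{equation}\label{eq:lower}
\sum_{\mu\in\Lambda^m,\,\nu\in\Lambda^n}\|P(t_\mu^*t_\nu)\|_\omega^2\ge C^{-1}\rho^n.
\end{equation}

Put $p=m-m\wedge n$ and $q=n-m\wedge n$. The product $t_\mu^*t_\nu$ vanishes unless $\mu=\lambda\mu'$ and $\nu=\lambda\nu'$ for some $\lambda\in\Lambda^{m\wedge n}$, and then it equals $t_{\mu'}^*t_{\nu'}$. By \eqref{eq:MCE}, this is a sum of at most $M$ terms $t_\alpha t_\beta^*$ with $\alpha\in\Lambda^q$ and $\beta\in\Lambda^p$, where $M\le Ce^{-h|m-n|}\max(\rho^p,\rho^q)$ by nondegeneracy.

By \eqref{eq:state} the vectors $t_\alpha t_\beta^*$ are orthogonal, with squared norms at most $C\rho^{-p}$. In the equation $\mu'\alpha=\nu'\beta$, each of $\mu'$ and $\nu'$ determines the other. So a given $t_\alpha t_\beta^*$ occurs for at most $C\min(\rho^p,\rho^q)$ pairs $(\mu',\nu')$. The Cauchy--Schwarz and Bessel inequalities now show that, for each unit vector $\zeta\in L^2(B,\omega)$,
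\[
\sum_{\mu,\nu}|\langle t_\mu^*t_\nu,\zeta\rangle|^2\le C\rho^{m\wedge n}M\min(\rho^p,\rho^q)\rho^{-p}\le Ce^{-h|m-n|}\rho^n.
\]
Sum this over an orthonormal basis for the range of $P$, and compare with \eqref{eq:lower}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rank}]
Suppose that $k>l$. Take $\mathsf v$ from Lemma~\ref{lem:state}, and choose $c\in\RR^k$ with $|c|=1$ and $\mathsf vc=0$. Fix a large integer $b$. For large $N$ put
\[
p_r=\lfloor N(\one+rc/b)\rfloor\quad(0\le r\le b),\qquad W_r=S_{p_{r-1}}^*S_{p_r}\quad(1\le r\le b).
\]
Then $W_1\cdots W_b=S_{p_0}^*S_{p_b}$. By \eqref{eq:step} and Proposition~\ref{prop:homs}(3), there are contractions $Y_r$ over $B_{KN/b}$ with $\|Y_r-W_r\|\to0$ as $N\to\infty$, where $K$ does not depend on $b$.

Take $\varepsilon$ small and $T$ large, and let $\omega,\theta_0,a$ be given by Lemma~\ref{lem:state}. Put $z_r=e^{ia\cdot(p_r-p_{r-1})/N}$. For any $\theta$, \eqref{eq:cocycle} gives $\|\beta_\theta(W_r)-z_rW_r\|_2=\|u_{p_r}(\theta)-z_ru_{p_{r-1}}(\theta)\|_\omega$. Since $\mathsf v(p_r-p_{r-1})$ is bounded and $w(\theta)\to1$ as $\theta\to0$, it follows that
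\[
\|\gamma_{\theta_0/N+\theta}(Y_r)-z_rW_r\|_2\le2\varepsilon+o(1)\quad\text{uniformly for }|\theta|\le T/N.
\]
Let $Y_r'$ be the average of $\bar z_r\gamma_{\theta_0/N+\theta}(Y_r)$ against the Fej\'er kernel of order $M=\lfloor N/b^2\rfloor$ on the $l$-torus. This kernel has mass at most $Cb^2/T$ outside $|\theta|\le T/N$. So $Y_r'$ is a contraction and $\|Y_r'-W_r\|_2\le2\varepsilon+Cb^2/T+o(1)$. Now telescope, keeping the factors $W_r$ on the right, and use \eqref{eq:2norm}. For suitable $\varepsilon$ and $T$ and all large $N$, we obtain
\begin{equation}\label{eq:close}
\|Y_1'\cdots Y_b'-S_{p_0}^*S_{p_b}\|_2\le\eta.
\end{equation}

The entries of $Y_r'$ lie in $B_n$ for $n=\lceil KN/b\rceil$, and they are sums of homogeneous elements whose gauge degrees have norm at most $M$. Let $B(q,q')$ be the span of the $s_\mu s_\nu^*$ with $\mu\in\Gamma^q$ and $\nu\in\Gamma^{q'}$. Then $B(q,q')B(q',q'')\subset B(q,q'')$. A homogeneous element of $B_n$ of degree $j$ lies in $B(q,q-j)$ for every $q\ge n\one$. Starting from $q=(n+bM)\one$, we deduce that the entries of $Y_1'\cdots Y_b'$ lie in $B_{n+2bM}$.

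There is $C_\Gamma$ such that $\dim B_r\le e^{C_\Gamma(r+1)}$ for all $r$. So \eqref{eq:close} and Lemma~\ref{lem:count} give
\[
c_0e^{h(N-1)}\le\exp\big(C_\Gamma((K+2)N/b+2)\big)
\]
for all large $N$. This is impossible if we choose $b>C_\Gamma(K+2)/h$.
\end{proof}

\section{Classification and its critical exponent}

The Kirchberg--Phillips theorem says that unital Kirchberg algebras satisfying the UCT are isomorphic if and only if the triples $(K_0,[1],K_1)$ are \cite{Ki,Ph}. Combining it with our results gives the following.

\begin{cor}
Let $\Lambda$ be an admissible $k$-graph and $\Gamma$ an admissible $l$-graph.
\begin{itemize}
\item[(1)] The algebras $C^*(\Lambda)$ and $C^*(\Gamma)$ have isomorphic triples $(K_0,[1],K_1)$ if and only if there is an isomorphism between them which carries the $*$-algebra of almost Lipschitz elements of one onto that of the other.
\item[(2)] If both graphs are nondegenerate, and there is an isomorphism which is $\alpha$-H\"older in both directions for some $\alpha>1$, then $k=l$.
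\end{itemize}
\end{cor}

\begin{proof}
For (1), apply the Kirchberg--Phillips theorem, Theorem~\ref{thm:iso} and Proposition~\ref{prop:homs}(1). For (2), apply Theorem~\ref{thm:rank} to the isomorphism and its inverse.
\end{proof}

The exponent is also sharp for embeddings.

\begin{cor}
Let $\Lambda$ be an admissible $k$-graph. Then there is a log-Lipschitz unital embedding of $C^*(\Lambda)$ in $\Oo_2$. If $\Lambda$ is nondegenerate and $k\ge2$, there is no summable one.
\end{cor}

\begin{proof}
A unital embedding exists by \cite{KiP}, and $C^*(\Lambda)$ is simple. Now apply Theorems~\ref{thm:dense} and~\ref{thm:rank}.
\end{proof}

Finally, we return to the example in the introduction. The graph of $\Oo_2^{\otimes k}$ is admissible, and it is nondegenerate by Example~\ref{ex:nondeg}.

\begin{cor}
For all $k>l\geq1$, there is an isomorphism of $\Oo_2^{\otimes k}$ onto $\Oo_2^{\otimes l}$ which is $\alpha$-H\"older in both directions for every $\alpha<1$. No unital homomorphism of $\Oo_2^{\otimes k}$ into the algebra of a finite $l$-graph with no sources is $\alpha$-H\"older for any $\alpha>1$. In particular, there is no unital $*$-homomorphism of complex Leavitt algebras from $L_2^{\otimes k}$ to $L_2^{\otimes l}$.
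\end{cor}

\begin{proof}
The first two statements follow from Elliott's theorem and Theorems~\ref{thm:iso} and~\ref{thm:rank}. A unital $*$-homomorphism as in the last statement takes the generators to a Cuntz--Krieger family, so it extends to a summable homomorphism of the $C^*$-algebras.
\end{proof}

\end{document}
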